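\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\la}{\lessapprox}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Langmuir Waves and Stability of the Maxwellian for the Weakly Collisional Vlasov-Poisson-Fokker-Planck System in $\R^3$}
\author{Claude}
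\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Vlasov-Poisson-Fokker-Planck system in $\R^3$, with unscreened Coulomb interaction, as the collision frequency $\nu$ tends to zero. The Green's function contains Langmuir waves that are damped only at the rate $\nu$, and we show that they disperse at the rate $t^{-3/2}$ uniformly in $\nu$. We then prove that the Maxwellian is nonlinearly stable under localized neutral Sobolev perturbations of size $\eps\lesssim\nu^{1/4+\delta}$, for every $\delta>0$. The solution stays within $O(\nu^{-\delta}\eps^2)$ of the linear solution for all time, and the electric field is $O(\eps)$ in $L^2_tL^\infty_x$. This size is larger than the Sobolev threshold $\nu^{1/3}$ of the periodic problem. For perturbations with no localization and no velocity regularity, stability holds at size $\nu^{1/2}$.
\end{abstract}

\tableofcontents

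\section{Introduction}

The Vlasov-Poisson-Fokker-Planck (VPFP) system describes electrons that move through a fixed background of ions and collide with a thermal bath. In units of the plasma frequency and the Debye length, it is
\begin{equation}\label{VPFP}
\partial_tF+v\cdot\nabla_xF+E\cdot\nabla_vF=\nu\nabla_v\cdot(\nabla_vF+vF),\qquad
E=\nabla_x\Delta_x^{-1}\Big(\int_{\R^3}F\,dv-1\Big),
\end{equation}
where $(t,x,v)\in\R_+\times\R^3\times\R^3$ and $0<\nu\le1$ is the collision frequency. In a hot plasma $\nu$ is very small.

For fixed $\nu$, the behavior near the Maxwellian $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$ is well understood. Small perturbations decay exponentially \cite{HJ,LYSZ}, and Zhong \cite{Zhong} obtained the Green's function and the pointwise behavior of small solutions for $\nu=1$. The decay in these works is caused by collisions. It sets in at the time $1/\nu$, and the dependence of the admissible perturbations on $\nu$ is not tracked.

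On the torus, the limit $\nu\to0$ has been studied in depth, following the work of Mouhot and Villani \cite{MV} on Landau damping. We refer to \cite{LB,Tr} for the linear problem. Nonlinear stability holds for Sobolev perturbations of size $\nu^{1/3}$, by Bedrossian \cite{Bed} for Fokker-Planck collisions and by Chaturvedi, Luk and Nguyen \cite{CLN} for Landau collisions. Larger perturbations have been treated in Gevrey classes \cite{BZZ,Luo1}. In Sobolev spaces, plasma echoes cause norm inflation once the size exceeds $\nu^{1/3}$ by a power of $|\log\nu|$ \cite{Luo2,ZZ2}. Without velocity regularity the threshold is $\nu^{1/2}$ \cite{ZZ1}.

All these periodic results use a uniform Penrose condition, which fails in $\R^3$ at low frequency. For $\nu=0$, Bedrossian, Masmoudi and Mouhot \cite{BMM2} and Han-Kwan, Nguyen and Rousset \cite{HNR} showed that the linearized field contains Langmuir waves, which behave like Klein-Gordon waves. Nonlinear collisionless results in $\R^3$ have been obtained for screened interactions \cite{BMM1}, for the Poisson equilibrium \cite{IPWW,NWZ}, and for equilibria with a nontrivial survival threshold \cite{Ng}. They do not include the Maxwellian with the Coulomb force.

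In this paper we treat \eqref{VPFP} in $\R^3$ for all $0<\nu\le1$. With $F=M+\sqrt Mf$ and $L=\Delta_v-\frac{|v|^2}4+\frac32$, the system becomes
\begin{equation}\label{eqf}
\partial_tf+v\cdot\nabla_xf-v\sqrt M\cdot E-\nu Lf=E\cdot\Big(\frac v2-\nabla_v\Big)f,\quad E=\nabla_x\Delta_x^{-1}\!\int f\sqrt M\,dv,\quad f(0)=f_0 .
\end{equation}
Let $(f_\lin,E_\lin)$ be the solution with the same data when the right-hand side is dropped. Let $G(t,\xi)$ be the density $\int\hat f_\lin\sqrt M\,dv$ at the frequency $\xi$ when $\hat f_0(\xi)=\sqrt M$. This entry of the Green's function determines the field for arbitrary data; see \eqref{rep}.

\medskip\noindent\textbf{Notations.} The Fourier transform in $x$ is $\hat f$, with variable $\xi$, and $r=|\xi|$. We put $\jb y=(1+|y|^2)^{1/2}$. The constants $c,C$ and those in $\lesssim$ never depend on $\nu$ or $t$. We fix a smooth cutoff $\chi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and write $\chi(D)$ for the multiplier $\chi(|\xi|)$. Define
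$$
\|f\|_{X^k}^2=\|f\|^2_{H^k_xL^2_v}+\|E\|^2_{L^2},\qquad
\|f\|_{Z^N}=\sum_{|\alpha|+|\beta|\le N}\|(1+|x|+|v|)^N\partial_x^\alpha\partial_v^\beta f\|_{L^2_{x,v}},
$$
where $E$ is the field of $f$. We call $f_0$ neutral if $\iint f_0\sqrt M\,dxdv=0$.

\medskip
Our first theorem concerns the linear problem.

\begin{thm}\label{thm1}
There are $\nu_0,r_0,c>0$ and an integer $N_0$ with the following properties.

(1) For $\nu\le\nu_0$ and $\nu^{1/2}\le r\le r_0$,
$$G(t,\xi)=2\re\big(b\,e^{(i\omega-\gamma)t}\big)+O(re^{-crt}),$$
where $b=\frac12+O(r^2)$, $\omega=1+\frac32r^2+O(r^4)$ and $\gamma\ge c(\nu+e^{-1/(2r^2)})$.

(2) For $0<\nu\le1$, $\|E_\lin\|_{L^2(\R_+;L^\infty_x)}\le C\|f_0\|_{X^1}$.

(3) For $0<\nu\le1$ and neutral $f_0$,
\begin{equation}\label{linE}
|E_\lin(t,x)|\le C\jb t^{-3/2}e^{-c\nu t}\|f_0\|_{Z^{N_0}} .
\end{equation}
Moreover, for every $\delta>0$ there is $N$ such that
\begin{equation}\label{linf}
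\|f_\lin(t,x)\|_{L^2_v}\le C_\delta\,\nu^{-\delta}\jb t^{-3/2}\|f_0\|_{Z^N}.
\end{equation}
\end{thm}

The main result is the following.

\begin{thm}\label{thm2}
Let $\delta>0$ and let $k\ge2$ be an integer. There are $N,\eps_0,C$, depending only on $\delta$ and $k$, such that the following holds for all $0<\nu\le1$. If $f_0$ is neutral and
$$\eps:=\|f_0\|_{Z^N}\le\eps_0\,\nu^{\frac14+\delta},$$
then \eqref{eqf} has a unique solution $f\in C([0,\infty);X^k)$, and
\begin{gather}
\|f(t)\|_{X^k}\le C\eps e^{-c\nu t},\qquad \|E\|_{L^2(\R_+;L^\infty_x)}\le C\eps,\label{m1}\\
\sup_{t\ge0}\|f(t)-f_\lin(t)\|_{X^k}+\|E-E_\lin\|_{L^2(\R_+;L^\infty_x)}\le C\nu^{-\delta}\eps^2.\label{m2}
\end{gather}
In particular, for all $(t,x)$,
\begin{equation}\label{m3}
|E(t,x)|\le C\eps\jb t^{-3/2}+C\nu^{-\delta}\eps^2,\qquad
\|f(t,x)\|_{L^2_v}\le C\nu^{-\delta}\big(\eps\jb t^{-3/2}+\eps^2\big).
\end{equation}
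\end{thm}

For rough data we have a whole-space counterpart of the stability theorem in \cite{ZZ1}.

\begin{thm}\label{thm3}
Let $k\ge2$. There is $\eps_0>0$ such that, if $0<\nu\le1$ and $\eps:=\|f_0\|_{X^k}\le\eps_0\nu^{1/2}$, then \eqref{eqf} has a unique solution $f\in C([0,\infty);X^k)$. It satisfies \eqref{m1}, and the left-hand side of \eqref{m2} is at most $C\nu^{-1/2}\eps^2$.
\end{thm}

\begin{remark}
Collisional damping alone gives only $\|E\|_{L^2_tL^\infty_x}\lesssim\nu^{-1/2}\eps$, and the energy method based on it requires $\eps\lesssim\nu$. The second bound in \eqref{m1} is therefore a collisionless effect. Since $\nu^{-\delta}\eps\le\nu^{1/4}$, the bounds \eqref{m1} and \eqref{m3} also give the rate $|E(t,x)|\le C\eps\jb t^{-1/5}$ uniformly in $\nu$.
\end{remark}

\begin{remark}
To our knowledge, Theorem \ref{thm2} is the first stability result for the Maxwellian with weak collisions and Coulomb force in $\R^3$ that reaches the size $\nu^{1/3}$, and it goes beyond that size. The norms that inflate in \cite{Luo2,ZZ2} are high-order norms of the transport profile, so the comparison with the torus concerns the size of the data and not identical conclusions. We do not claim that $1/4$ is optimal. We also do not prove the rate $t^{-3/2}$ for the remainder $E-E_\lin$.
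\end{remark}

We now describe the proof. An energy identity for the adjoint equation turns the dispersive estimate for $G$ into a Strichartz estimate for arbitrary kinetic data and sources. This is a dissipative version of the $TT^*$ argument (see \cite{KT}), and it gives Theorem \ref{thm3}. For Theorem \ref{thm2} we show that the quadratic correction to $f_\lin$ has size $\nu^{-\delta}\eps^2$. It then lies below $\nu^{1/2}$ and can be treated as rough.

The difficulty is that $E$ decays like $t^{-3/2}$, while $\nabla_vf$ grows like $t$ until the time $\nu^{-1/3}$. A direct estimate of the quadratic term thus loses $\nu^{-1/6}$ and stops at the size $\nu^{1/3}$. Since $M$ has unbounded support, every Langmuir wave resonates with some particles, and the denominators $\omega\pm\xi\cdot v$ of a normal form vanish. We use three facts instead.
\begin{enumerate}
\item At times of order $T$, a particle stays in resonance only for a time $T^{1/2}$. Its velocity changes by $T^{-1}$ rather than $T^{-1/2}$.
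\item A wave survives until the time $T$ only if $\gamma\lesssim1/T$. By the lower bound on $\gamma$, the particles that resonate with it have density $M(v)\lesssim1/T$.
\item These particles produce an echo only through nearly collinear frequencies.
\end{enumerate}
The third fact is the mechanism found in \cite{BMM1} for screened interactions. We also use a hypocoercive corrector as in \cite{DMS}, the normal form method of \cite{Sh}, applied to plasma oscillations in \cite{Guo1}, and the weight $e^{-\Phi}$ of \cite{Guo2}.

Section \ref{s2} contains the spectral analysis. In Section \ref{s3} we estimate the Green's function and prove Theorem \ref{thm1}. Theorems \ref{thm2} and \ref{thm3} are proved in Section \ref{s4}.

\section{Spectral analysis}\label{s2}

From now on we work with $u=f/\sqrt M$ in $\cH=L^2(M\,dv)$, and we carry the norms $X^k$ over to $u$. The norm of $L^2_x\cH$ is $\|\cdot\|$. Put $\rho[u]=\int uM\,dv$, $j[u]=\rho[vu]$ and $E[u]=\nabla\Delta^{-1}\rho[u]$. Let $\nabla^*=v-\nabla_v$ be the adjoint of $\nabla_v$ in $\cH$. Then \eqref{eqf} reads
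\begin{equation}\label{equ}
\cT u-v\cdot E[u]=\nabla^*\!\cdot(E[u]u),\qquad \cT=\partial_t+v\cdot\nabla_x+\nu\nabla^*\!\cdot\nabla_v .
\end{equation}
Expansion in Hermite polynomials gives, for $0\le l\le n$,
\begin{equation}\label{herm}
\|\nabla_v^n\nabla^*g\|_\cH\lesssim\|\nabla_v^{n+1}g\|_\cH+\|g\|_\cH,\qquad
\|\nabla_v^lg\|_\cH\lesssim\|g\|_\cH^{1-l/n}\big(\|\nabla_v^ng\|_\cH+\|g\|_\cH\big)^{l/n}.
\end{equation}

Let $U(t)$ be the semigroup of $\cT u=v\cdot E[u]$, and let $S(t)$ be that of $\cT u=0$. The latter is Markovian and contracts $L^2_x\cH$. Set
$$a(t)=\frac{1-e^{-\nu t}}\nu,\qquad \sigma(t)=\nu\int_0^ta(\tau)^2d\tau .$$
Then $\nu a\le1$, $\nu a^3\le\nu a^2t\le3\sigma$, $t^n|a^{(n)}|\lesssim a$ and $t^n|\sigma^{(n)}|\lesssim\sigma$. Write $g^\sharp(\xi,\eta)=\int\hat g(\xi,v)e^{-i\eta\cdot v}M\,dv$. The following formulas, in which $e=e(x)$ is a vector field, are checked by substitution:
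\begin{gather}
S(t)e=(e^{\sigma\Delta}e)(x-av),\qquad S(t)(v\cdot e)=a'v\cdot S(t)e-\nu a^2S(t)\dv e,\label{S1}\\
\nabla_vS(t)=S(t)(a'\nabla_v-a\nabla_x),\label{S2}\\
(S(t)g)^\sharp(\xi,\eta)=g^\sharp(\xi,\eta_t)\exp\Big(-\nu\int_0^t|\eta_\tau|^2d\tau\Big),\qquad \eta_\tau=a'(\tau)\eta+a(\tau)\xi.\label{S3}
\end{gather}

\begin{lem}\label{hypo}
Let $0<\nu\le1$ and $\cT u-v\cdot E[u]=\nabla^*\!\cdot g$. For each $k\ge0$ there is a functional $\cE_k\approx\|u\|_{X^k}^2$ such that
$$\frac d{dt}\cE_k+c\nu\cE_k\lesssim\nu^{-1}\|g\|^2_{H^k_x\cH}.$$
If $g=0$, then $\|\hat u\|_\xi^2:=\|\hat u\|_\cH^2+|\hat E|^2$ satisfies $\|\hat u(t)\|_\xi\lesssim e^{-c\nu t}\|\hat u(0)\|_\xi$ for each $\xi\ne0$.
\end{lem}

\begin{proof}
Let $\mathbb P=\xi\otimes\xi/r^2$ and $\Theta=\rho[(v\otimes v-I)u]$. Then
$$\partial_t\hat E=-\mathbb P\hat j,\qquad \partial_t\hat j=(1+r^2)\hat E-i\hat\Theta\xi-\nu\hat j+\rho[\hat g].$$
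We have $r|\hat E|=|\hat\rho|$ and $|\hat j|+|\hat\Theta|\lesssim\|\hat u-\hat\rho\|_\cH\le\|\nabla_v\hat u\|_\cH$. Hence
\begin{align*}
\frac d{dt}\|\hat u\|_\xi^2&=-2\nu\|\nabla_v\hat u\|_\cH^2+2\re(\hat g,\nabla_v\hat u)_\cH,\\
\frac d{dt}\re(\hat j\cdot\overline{\hat E})&\ge\frac12(|\hat E|^2+|\hat\rho|^2)-C\|\nabla_v\hat u\|_\cH^2-C\|\hat g\|_\cH^2 .
\end{align*}
Use $\|\hat u\|_\xi^2-c_1\nu\re(\hat j\cdot\overline{\hat E})$ with $c_1$ small, multiply by $\jb\xi^{2k}$ and integrate in $\xi$.
\end{proof}

In particular $|G(t,\xi)|\lesssim e^{-c\nu t}$. Let $u=U(t)u_0$, and let $\rho^0,j^0$ be the moments of $S(t)u_0$. Put $\psi=a^2/2+\sigma$, so that $\psi'=a$. Duhamel's formula and \eqref{S1} give
$$\hat\rho+K*\hat\rho=\hat\rho^0,\qquad K(t)=a(t)e^{-r^2\psi(t)},$$
where $*$ is the convolution on $[0,t]$. Denote the Laplace transform by a tilde and put $\mathcal D=1+\tilde K$. For $\hat u_0=1$ we have $\hat\rho^0=e^{-r^2\psi}$, so $\tilde G=(1-r^2\tilde K)/(z\mathcal D)$. Thus $z\tilde G+r^2=(1+r^2)/\mathcal D$. The field of $\rho^0$ has time derivative $-\mathbb P\hat j^0$, and we obtain
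\begin{equation}\label{rep}
(1+r^2)\hat E(t)=G(t)\hat E(0)-(G*\mathbb P\hat j^0)(t)-i\xi\hat\rho^0(t).
\end{equation}

\begin{lem}\label{spec}
For every sufficiently small $r_0>0$ there are $\nu_0,c>0$ such that the following holds for $\nu\le\nu_0$.

(1) If $r\ge r_0/4$, then $|G(t,\xi)|\lesssim e^{-crt}$.

(2) If $\nu^{1/2}/4\le r\le2r_0$, then $G=2\re(be^{\lambda t})+O(re^{-crt})$. Here $\lambda=i\omega-\gamma$ and $b=\frac12+O(r^2)$ are smooth functions of $r$, and
\begin{gather}
\big|\partial_r^n\big(\lambda-i+\tfrac\nu2-\tfrac{3i}2r^2\big)\big|\lesssim r^{4-n},\qquad |\partial_r^nb|\lesssim r^{-n},\label{lam}\\
\gamma\gtrsim\nu+e^{-1/(2r^2)}.\label{gam}
\end{gather}
The constants in \eqref{lam} do not depend on $r_0$.
\end{lem}

\begin{proof}
Put $\theta=\nu/r\le4\nu^{1/2}$ and $\zeta=z/r$. Let $a_\theta,\psi_\theta$ be the functions $a,\psi$ with $\nu$ replaced by $\theta$. Then
$$\mathcal D=1+r^{-2}Q_\theta(\zeta),\qquad \tilde G=\frac{1-Q_\theta(\zeta)}{z\mathcal D},\qquad Q_\theta(\zeta)=\int_0^\infty e^{-\zeta s}a_\theta(s)e^{-\psi_\theta(s)}ds .$$
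For small $\theta\ge0$, the function $a_\theta e^{-\psi_\theta}$ and all its derivatives in $(s,\theta)$ are $O(e^{-3s})$. So $Q_\theta$ is analytic for $\re\zeta>-2$, and $Q_\theta(0)=1$. Integration by parts gives
\begin{equation}\label{Q}
Q_\theta(\zeta)=\frac1{\zeta(\zeta+\theta)}-\frac3{\zeta^4}+\frac{10\theta}{\zeta^5}+O(|\zeta|^{-6}),\qquad |\zeta|\ge1,\ \re\zeta\ge-1,
\end{equation}
and this expansion may be differentiated in $\zeta$ and $\theta$. Moreover,
\begin{equation}\label{Q0}
Q_0(\zeta)=\int\frac{v_1^2M\,dv}{\zeta^2+v_1^2}\quad(\re\zeta>0),\qquad \im Q_0(iy)=-\sqrt{\pi/2}\;ye^{-y^2/2}.
\end{equation}
Hence $Q_0$ omits $(-\infty,0]$ on $\re\zeta\ge0$. By compactness, for each $R$ there is $c\in(0,\frac12)$ such that, for small $\theta$,
\begin{equation}\label{pen}
|r^2+Q_\theta(\zeta)|\ge c\qquad\text{if }|\zeta|\le R,\ \re\zeta\ge-c .
\end{equation}

(1) By \eqref{Q} and \eqref{pen}, $|\mathcal D|\gtrsim1$ on $\re\zeta\ge-c$, with $c$ depending on $r_0$. There $r\tilde G-(\zeta+1)^{-1}=O(\jb\zeta^{-2})$. We invert the Laplace transform on the line $\re\zeta=-c$.

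(2) Let $\Omega=\{\re z\ge-cr\}$ and let $\Omega_\pm=\Omega\cap\{|z\mp i|\le\frac1{10}\}$, which are convex. Since $\nu\lesssim r^2$, on $\Omega_\pm$ we have
$$\mathcal D=1+\frac1{z(z+\nu)}-\frac{3r^2}{z^4}+\mathcal R,\qquad|\partial_z^m\partial_r^n\mathcal R|\lesssim r^{4-n}.$$
Rouch\'e's theorem gives a zero $\lambda=i+O(r^2)$, and implicit differentiation gives the first bound in \eqref{lam}. On $\Omega_+$ we write $\mathcal D=(z-\lambda)\mathcal D_1$, where $\mathcal D_1=(z+i)z^{-2}+O(r^2)$ in $C^1$. Thus $\tilde G=\Gamma(z)/(z-\lambda)$, with $\Gamma=z/(z+i)+O(r^2)$ in $C^1$. The residue $b=\Gamma(\lambda)=(1-Q_\theta(\lambda/r))/(\lambda\partial_z\mathcal D(\lambda))$ has the stated properties. The set $\Omega_-$ is treated by conjugation. We claim that
\begin{equation}\label{Grem}
\tilde G-\frac b{z-\lambda}-\frac{\bar b}{z-\bar\lambda}-\frac{1-2\re b}{z+1}=O(r\jb z^{-2})\quad\text{on }\Omega .
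\end{equation}
On $\Omega_\pm$ this follows from the estimate for $\Gamma$. Elsewhere it is enough to show $\tilde G-z/(1+z^2)=O(r\jb z^{-2})$. For $|z|\ge Rr$, with $R$ a large constant, this follows from
$$\tilde G=\frac{z(1+O(r^2|z|^{-2}))}{1+z^2+O(r|z|^{-1})}.$$
For $|z|\le Rr$, both terms are $O(r)$ by \eqref{pen}. Inverting \eqref{Grem} on $\re z=-cr$ gives the decomposition of $G$.

By Lemma \ref{hypo}, $\tilde G$ has no pole in $\re z>-c\nu$, so $\gamma\ge c\nu$. Next, $|\mathcal D(i\omega)|\lesssim\gamma$ because $\mathcal D(\lambda)=0$. By \eqref{Q}, replacing $Q_\theta$ by $Q_0$ changes $\mathcal D(i\omega)$ by $O(\nu)$. So \eqref{Q0} gives $\gamma+\nu\gtrsim e^{-\omega^2/(2r^2)}\gtrsim e^{-1/(2r^2)}$, and \eqref{gam} follows.
\end{proof}

We now fix $r_0$ small. By \eqref{lam}, for $\xi,\xi'$ in the annulus $\mathcal A=\{\nu^{1/2}/2\le|\xi|\le r_0\}$,
\begin{equation}\label{hess}
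|\nabla\omega(\xi)|\lesssim r_0,\qquad \nabla\omega(\xi)-\nabla\omega(\xi')=3(\xi-\xi')+O(r_0^2|\xi-\xi'|).
\end{equation}
Since $0\le\gamma\lesssim r^2$ and $|\partial_r^2\gamma|\lesssim1$, Taylor's formula with a step of order $\gamma^{1/2}$ gives $|\partial_r\gamma|\lesssim\gamma^{1/2}$ on $\mathcal A$. Consequently,
\begin{equation}\label{damp}
|\partial_t^n\partial_\xi^\alpha e^{-\gamma t}|\lesssim t^{-n}(t^{1/2}+r^{-1})^{|\alpha|}e^{-\gamma t/2}\qquad\text{on }\mathcal A.
\end{equation}

\section{Green's function}\label{s3}

We first estimate the electric field, with constants uniform in $\nu$. We then study the particles that resonate with the Langmuir waves, allowing the loss of a small power of $\nu$.

\subsection{The electric field}

\begin{lem}\label{osc}
Let $t\ge1$, and let $\beta$ be supported in $\mathcal A$ with $|\partial^\alpha\beta|\lesssim(t^{1/2}+r^{-1})^{|\alpha|}$ for $|\alpha|\le n$, where $n\ge4$. Then $I=\int e^{ix\cdot\xi\pm it\omega}\beta\,d\xi$ satisfies $|I|\lesssim t^{-3/2}$. If $r\gtrsim t^{-1/2}$ and $|x\pm t\nabla\omega|\ge\Lambda t^{1/2}$ on the support of $\beta$, then $|I|\lesssim\Lambda^{-n}$.
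\end{lem}

\begin{proof}
The part of $\beta$ cut off by $\chi(t^{1/2}r)$ contributes $O(t^{-3/2})$. For $r\gtrsim t^{-1/2}$, the phase $\phi=x\cdot\xi\pm t\omega$ satisfies $|\partial^\alpha\phi|\lesssim t^{|\alpha|/2}$ when $|\alpha|\ge2$. We integrate by parts $n$ times with the operator $(1+t^{-1}|\nabla\phi|^2)^{-1}(1-it^{-1}\nabla\phi\cdot\nabla)$. This bounds the integral by $\int_{\operatorname{supp}\beta}\jb{t^{-1/2}\nabla\phi}^{-n}d\xi$. Both claims follow, since $\nabla\omega$ is bi-Lipschitz by \eqref{hess}.
\end{proof}

Define $\|E\|_{Y^k}=\|\chi(D)E\|_{L^\infty}+\|(1-\chi(D))E\|_{H^k}$. For $k\ge2$ and $0\le n\le k$,
\begin{equation}\label{prod}
\|E\|_{L^\infty}\lesssim\|E\|_{Y^k},\qquad\|Eg\|_{H^n_x\cH}\lesssim\|E\|_{Y^k}\|g\|_{H^n_x\cH}.
\end{equation}

\begin{prop}\label{str}
Let $0<\nu\le1$, $k\ge0$, and $\cT u-v\cdot E[u]=g_0+\nabla^*\!\cdot g$ on an interval $[t_0,t_1)$. Then, on this interval,
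$$\|u\|_{L^\infty_tX^k}+\|E[u]\|_{L^2_tY^{k+1}}\lesssim\|u(t_0)\|_{X^k}+\|g_0\|_{L^1_tX^k}+\nu^{-1/2}\|g\|_{L^2_tH^k_x\cH}.$$
\end{prop}

\begin{proof}
Since $\nabla_x$ commutes with the equation, we may take $k=0$. The bound on $u$ is the energy identity. Let $\mathcal Cu=\jb DE[u]$, a bounded operator from $X^0$ to $L^2$. At the frequency $\xi$, $\widehat{\mathcal Cu}=-i(\xi/r)(\hat u,r/\jb r)_\xi$, and the constant function $r/\jb r$ is a unit vector for $\|\cdot\|_\xi$. Hence $\mathcal CU(t)\mathcal C^*$ is the Fourier multiplier $G(t,\xi)\mathbb P$. We have
\begin{equation}\label{ker}
\big\|\mathcal F^{-1}\big(\chi(r)^2\jb r^{-2}G(t)\mathbb P\big)\big\|_{L^\infty}\lesssim\jb t^{-3/2},\qquad\sup_{r\ge1}|G(t,\xi)|\lesssim e^{-ct}.
\end{equation}
For $\nu\ge\nu_0$ this follows from Lemma \ref{hypo}. For $\nu\le\nu_0$, the frequencies $r\le\nu^{1/2}$ contribute $O(\nu^{3/2}e^{-c\nu t})$. The others are covered by Lemma \ref{spec}, \eqref{damp} and Lemma \ref{osc}.

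For a test field $\varphi$, put $w(s)=\int_s^{t_1}U(t-s)^*\mathcal C^*\varphi(t)\,dt$. The generator of $U$ is the sum of $-\nu\nabla^*\!\cdot\nabla_v$ and an operator that is skew-symmetric in $X^0$. So
$$\|w(s)\|_{X^0}^2+2\nu\int_s^{t_1}\|\nabla_vw\|^2dt=2\re\iint_{s<t<t'<t_1}\big(\mathcal CU(t'-t)\mathcal C^*\varphi(t),\varphi(t')\big)\,dt\,dt'.$$
Take $\varphi=\chi(D)\jb D^{-1}\varphi_1$ with $\|\varphi_1\|_{L^2_tL^1_x}\le1$, or $\varphi=(1-\chi(D))\varphi_2$ with $\|\varphi_2\|_{L^2_{t,x}}\le1$. In both cases the right-hand side is $O(1)$, by \eqref{ker} and Young's inequality. The result follows by duality from
$$\int(\mathcal Cu,\varphi)\,dt=(u(t_0),w(t_0))_{X^0}+\int(g_0,w)_{X^0}dt+\int(g,\nabla_vw)\,dt.\qedhere$$
\end{proof}

For the rest of this section, $f_0=\sqrt Mu_0$ is neutral and $\|f_0\|_{Z^N}\le1$.

\begin{lem}\label{dec}
Let $\nu\le\nu_0$, let $n_0$ be given, and let $N$ be large enough. Then
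$$\big(1-\chi(2r\nu^{-1/2})\big)\hat E_\lin(t,\xi)=\sum_\pm e^{\pm i\omega t}\beta_\pm(t,\xi)+O\big(\jb\xi^{-6}\jb{t\xi}^{-6}\big),$$
where $\beta_\pm$ is supported in $\{t\ge1\}\times\mathcal A$ and
\begin{equation}\label{amp}
|\partial_t^n\partial_\xi^\alpha\beta_\pm|\lesssim t^{-n}(t^{1/2}+r^{-1})^{|\alpha|}e^{-\gamma t/4},\qquad n+|\alpha|\le n_0 .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{S3}, $\hat\rho^0=e^{-\sigma r^2}u_0^\sharp(\xi,a\xi)$ and $\hat j^0=ie^{-\sigma r^2}(a'\nabla_\eta-\nu a^2\xi)u_0^\sharp(\xi,a\xi)$. For $r\ge\nu^{1/2}/2$ we have $\nu\lesssim r$. Also $ar\approx rt$ when $\nu t\le1$, and $\sigma r^2\gtrsim rt$ when $\nu t\ge1$. Hence, for any fixed $m$,
\begin{equation}\label{free}
|\partial_t^n\partial_\xi^\alpha(\hat\rho^0,\hat j^0)|\lesssim r^{n-|\alpha|}\jb\xi^{-m}\jb{rt}^{-m},\qquad n\le1,\ |\alpha|\le n_0.
\end{equation}
By neutrality, $|\partial^\alpha\hat E(0,\xi)|\lesssim r^{-|\alpha|}\jb\xi^{-m}$.

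Insert Lemma \ref{spec} into \eqref{rep}, using the cutoff $\chi(2r/r_0)$ to separate its two cases. Every term that does not contain $e^{\lambda t}$ or $e^{\bar\lambda t}$ is an admissible remainder, and so is the part cut off by $\chi(t)$. For $t\ge1$, one integration by parts and \eqref{free} give
$$\Big|\int_0^t\big(1-\chi(4s/t)\big)e^{\lambda(t-s)}\hat j^0(s)\,ds\Big|\lesssim\jb{rt}^{-6}.$$
What remains is $e^{i\omega t}\beta_+$ and the analogous term with $\bar\lambda$. Here $\beta_+$ is the product of $1-\chi(t)$, a symbol of order zero supported in $\mathcal A$, and
$$e^{-\gamma t}\hat E(0)-\int_0^\infty e^{-i\omega s}\chi(4s/t)e^{-\gamma(t-s)}\mathbb P\hat j^0(s)\,ds .$$
Apply $\partial_t^n\partial_\xi^\alpha$ to the integral, and let $B$ be the right-hand side of \eqref{amp}. By \eqref{lam}, \eqref{damp} and \eqref{free}, the result has the form $\int_0^{t/2}e^{-i\omega s}q(s)\,ds$ with $|q|\lesssim B$ and $|q'|\lesssim B(r+t^{-1})\jb{rs}^{-2}$. Since $\omega\approx1$, one more integration by parts proves \eqref{amp}.
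\end{proof}

\subsection{The resonant particles}\label{s32}

Fix $k\ge2$ and $0<\delta_1<1/100$, and put
$$\Lambda=\nu^{-\delta_1},\qquad T_\nu=\nu^{-1/3},\qquad t_*=\Lambda/\nu .$$
In this subsection $\nu$ is small and $N$ is large, depending on $k$ and $\delta_1$. The constants in $\lesssim$ may depend on $k$ and $\delta_1$. We write $A\la B$ if $A\lesssim\Lambda^{C_0}B$ with an exponent $C_0$ that depends on $k$ only. Thus $|\log\nu|\la1$, and $a(t)\ge t/(2\Lambda)$ for $t\le t_*$. A quantity is \emph{negligible} if it is $O(\nu^n)$ for any preassigned $n$, once $N$ is large enough.

We decompose $U(t)u_0=u_1+u_{\rm rest}$, where
$$u_1=U(t)u_{1,0},\qquad u_{1,0}=\chi(D/\Lambda)\big(1-\chi(2\nu^{-1/2}D)\big)u_0 .$$
All frequencies of $u_1$ are at most $2\Lambda$, so $x$-derivatives of $u_1$ cost only powers of $\Lambda$.

Below, $T$ and $T'$ range over $\{2^n\Lambda^3:n\ge0\}$. Let $\varphi_T(s)=\chi(s/2T)-\chi(s/T)$. It is supported in $[T,4T]$, and $\sum_T\varphi_T(s)=1-\chi(s/\Lambda^3)$. By Lemmas \ref{dec} and \ref{osc}, the field $E_1=E[u_1]$ splits as
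$$E_1=E^w+E^r,\qquad E^w=\sum_TE^w_T,\qquad \hat E^w_T=\varphi_T(t)\sum_\pm e^{\pm i\omega t}\beta_\pm,$$
where
\begin{equation}\label{fields}
\begin{gathered}
|\hat E^w|\lesssim1,\qquad\|E^w\|_{L^\infty}\lesssim\jb t^{-3/2},\\
|\hat E^r|\la\jb{t\xi}^{-6}1_{r\le2\Lambda},\qquad\|E^r\|_{L^\infty}\la\jb t^{-3},\qquad\|E^r\|_{L^2}\la\jb t^{-3/2}.
\end{gathered}
\end{equation}
Accordingly, $u_1=S(t)u_{1,0}+u^r+u^{\rm near}+\sum_{T,T'}u_{T,T'}$, with
\begin{gather*}
u^r=\int_0^tS(\tau)\big(v\cdot E^r(t-\tau)\big)d\tau,\qquad
u^{\rm near}=\int_0^t\chi(\tau/\Lambda^3)S(\tau)\big(v\cdot E^w(t-\tau)\big)d\tau,\\
u_{T,T'}=\int_0^t\varphi_{T'}(\tau)S(\tau)\big(v\cdot E^w_T(t-\tau)\big)d\tau .
\end{gather*}
The term $u_{T,T'}$ vanishes unless $t\approx T+T'$. To estimate it, we consider
$$J=\int m(\tau)\varphi_{T'}(\tau)\varphi_T(t-\tau)\beta(t-\tau,\xi)\,e^{\pm i\omega(t-\tau)-ia(\tau)\xi\cdot v-\sigma(\tau)r^2}d\tau,\qquad \cJ=\int e^{ix\cdot\xi}J\,d\xi .$$
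Here $\beta$ is supported in $\mathcal A$ and satisfies \eqref{amp}, and $|m^{(n)}(\tau)|\lesssim\tau^{-n}$ on $[T',4T']$. By \eqref{S1}, $\nabla_v^lu_{T,T'}$ is a finite sum of terms $\cJ$, with coefficients of size at most $C(T')^l(\jb v+\nu T'^2)$.

\begin{lem}\label{kick}
Let $t\le t_*$ and $|v|\le\Lambda$. Put $\ell=\min(T,T')$ and $p(\xi)=\pm\omega+\xi\cdot v$.

(1) Up to a negligible term, $|J|\lesssim\ell\jb{\ell p}^{-2}$. Moreover, $J$ is negligible unless
$$r\ge\frac1{8\Lambda},\qquad T'\le\Lambda T_\nu,\qquad|v|\ge1,\qquad M(v)\lesssim\frac\Lambda T.$$

(2) $|\cJ|\la T^{-1}$, and $\cJ$ is negligible unless $|x-tv|\lesssim\Lambda T$.
\end{lem}

\begin{proof}
(1) If $r\le1/(4\Lambda)$, the $\tau$-derivative of the phase is $\mp\omega-a'\xi\cdot v$, which has modulus at least $1/2$. The higher derivatives of the phase are $O(\nu)$. Each derivative of the amplitude, including $e^{-\sigma r^2}$, gains $\ell^{-1}\le\Lambda^{-3}$. So $J$ is negligible, and we may insert the factor $1-\chi(8\Lambda r)$. If now $T'\ge\Lambda T_\nu$, then $\sigma r^2\gtrsim\Lambda$ and $J$ is again negligible.

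Let $T'\le\Lambda T_\nu$. Then $\nu\tau^2\Lambda\lesssim1$, so $e^{-i(a(\tau)-\tau)\xi\cdot v}$ can be put into the amplitude. With $s=t-\tau$, and using $r^{-1}\lesssim T^{1/2}$, we get
\begin{equation}\label{Jq}
J=e^{-it\xi\cdot v}\int e^{isp}q(s,\xi)\,ds,\qquad|\partial_s^n\partial_\xi^\alpha q|\lesssim\ell^{-n}T^{|\alpha|/2}e^{-\gamma T/4},
\end{equation}
where $s$ ranges over an interval of length $O(\ell)$ in $[T,4T]$. Hence $|J|\lesssim\ell\jb{\ell p}^{-n}e^{-\gamma T/4}$. This is negligible unless $|p|\le\Lambda/\ell\le\Lambda^{-2}$ and $\gamma T\le\Lambda$. Since $\Lambda^{-2}\lesssim r^2$, the first condition gives $r|v|\ge1-Cr^2$. Thus $|v|\ge1$ and $|v|^2\ge r^{-2}-C$. By \eqref{gam},
$$M(v)\lesssim e^{-1/(2r^2)}\lesssim\gamma\le\Lambda/T .$$

(2) We may assume \eqref{Jq} and $|v|\ge1$. Put $y=x-tv$. By Lemma \ref{osc}, for each $s$ the integral $\int e^{iy\cdot\xi+isp}q\,d\xi$ is $O(T^{-3/2})$. It is negligible unless
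\begin{equation}\label{ray}
|y+s\nabla p(\xi)|\lesssim\Lambda T^{1/2}\quad\text{for some $\xi$ in the support of $q$}.
\end{equation}
This forces $|y|\lesssim\Lambda T$. It also proves $|\cJ|\lesssim T^{-1}$ when $\ell\le T^{1/2}$.

Let $\ell\ge T^{1/2}$ and $\mu=\Lambda T^{-1/2}$. Up to a negligible error, we may replace $q$ by $\chi(p/\mu)q$. This preserves \eqref{Jq}, because $|\nabla p|\lesssim\Lambda$. Suppose that \eqref{ray} holds for $(s,\xi)$ and for $(s',\xi')$, and put $\vartheta=1-s'/s$. Subtracting and using \eqref{hess}, we find
\begin{equation}\label{two}
\vartheta\,(v+O(r_0))\pm3(\xi-\xi')=O(\mu+r_0^2|\xi-\xi'|).
\end{equation}
In particular, $|\xi-\xi'|\lesssim|\vartheta||v|+\mu$. Since $|p(\xi)|,|p(\xi')|\le2\mu$, we also have $|v\cdot(\xi-\xi')|\lesssim\mu+r_0|\xi-\xi'|$. The scalar product of \eqref{two} with $v$ therefore gives
$$|\vartheta||v|^2\lesssim\mu|v|+r_0|\vartheta||v|^2 .$$
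As $r_0$ is small, $|\vartheta|\lesssim\mu$. So the times $s$ satisfying \eqref{ray} lie in an interval of length $O(\Lambda T^{1/2})$, and $|\cJ|\lesssim\Lambda T^{-1}$.
\end{proof}

We shall also use the energy inequality for velocity derivatives. Let $\cT u-v\cdot E[u]=g_0$, with frequencies at most $\Lambda'$, and put $y_n=\|\nabla_v^nu\|$. Commuting the equation with $\nabla_v^n$ gives, for $n\ge1$,
\begin{equation}\label{yn}
y_ny_n'+\nu y_{n+1}^2\lesssim\big(\Lambda'y_{n-1}+\|E[u]\|_{L^2}+\|\nabla_v^ng_0\|\big)y_n .
\end{equation}
The same inequality holds at each frequency, with $\Lambda'=r$.

\begin{prop}\label{point}
For all $t\ge0$ and each fixed $n$, $\|\nabla_v^nu_1\|\lesssim(\Lambda\jb t)^n$. Moreover,
\begin{align}
\|\nabla_v^lu_1(t)\|&\la\min(\jb t,T_\nu)^l,&&0\le l\le2,\label{L2}\\
\|\nabla_v^lu_1(t)\|_{L^\infty_x\cH}&\la\jb t^{l-3/2},&&0\le l\le k+1 .\label{Linf}
\end{align}
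\end{prop}

\begin{proof}
The first bound follows from \eqref{yn} by induction. An integration by parts in $v$ gives $y_n^2\lesssim y_{n-1}(y_{n+1}+y_n)$. Put $B=1+\sup_ty_{n-1}$. If $y_n\ge C\Lambda T_\nu B$ with $C$ large, then $y_{n+1}\gtrsim y_n^2/B$, and \eqref{yn} shows that $y_n$ decreases. So $y_n\lesssim\Lambda T_\nu B$, which proves \eqref{L2}.

For $t\ge t_*$, \eqref{Linf} follows from Bernstein's inequality, the first bound, Lemma \ref{hypo} and \eqref{herm}, since $e^{-c\nu t/2}\lesssim t^{-3/2}$ there. Let $t\le t_*$. We treat the four parts of $u_1$ in turn.

If $g$ is a derivative of $u_0$, then $|S(t)g|^2\le S(t)|g|^2$ and \eqref{S3} give
$$\|S(t)g\|^2_{L^\infty_x\cH}\lesssim\int\big|(|g|^2)^\sharp(\xi,a\xi)\big|\,d\xi\lesssim\jb a^{-3}.$$
The frequency cutoffs are bounded on $L^\infty_x\cH$. With \eqref{S2}, this proves \eqref{Linf} for $S(t)u_{1,0}$.

Since $\nu a^2\lesssim\sigma^{1/2}$, the operator $\nu a^2\nabla e^{\sigma\Delta}$ is bounded on $L^2$ and $L^\infty$. For a field $e$ with frequencies at most $2\Lambda$, \eqref{S1} and the change of variables $v\mapsto x-av$ give
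$$\|\nabla_v^lS(\tau)(v\cdot e)\|_{L^\infty_x\cH}\la\jb\tau^l\min\big(\|e\|_{L^\infty},\,a(\tau)^{-3/2}\|e\|_{L^2}\big).$$
By \eqref{fields}, this proves \eqref{Linf} for $u^{\rm near}$. It does so for $u^r$ as well, using the first alternative for $\tau\le t/2$ and the second for $\tau\ge t/2$.

Finally, there are $\la1$ terms $u_{T,T'}$. The region $|v|\ge\Lambda$ is negligible, because $|\nabla_v^lu_{T,T'}|\lesssim\nu^{-C}\jb v$. By Lemma \ref{kick}, up to a negligible term $|\nabla_v^lu_{T,T'}|\la t^lT^{-1}$ on the set
$$\{v:\ |v|\le\Lambda,\ M(v)\lesssim\Lambda/T,\ |x-tv|\lesssim\Lambda T\},$$
and it is negligible for the other $|v|\le\Lambda$. This set has $M\,dv$-measure $\la T^{-1}(T/t)^3$. So the norm in $\cH$ is $\la t^lT^{-3/2}(T/t)^{3/2}=t^{l-3/2}$.
\end{proof}

The next lemma limits the echoes that $u^{\rm far}=u_1-u^{\rm near}$ can produce.

\begin{lem}\label{tube}
For $t\le\nu^{-1/2}$ and $|\eta|\le\nu^{-1}$,
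$$\int\big(|(u^{\rm far})^\sharp|+|\nabla_\eta(u^{\rm far})^\sharp|\big)(t,\xi,\eta)\,d\xi\la\jb t^{-1}\jb\eta^{-2}.$$
\end{lem}

\begin{proof}
For $\tau\le t$ we have $a\approx\tau$, $a'\approx1$ and $\nu a^2\le1$. By \eqref{S3}, the contribution of $S(t)u_{1,0}$ is at most $C\int\jb\xi^{-6}\jb{\eta_t}^{-6}d\xi$. Since $\jb\eta\lesssim\jb t\jb\xi\jb{\eta_t}$ and $\int\jb\xi^{-4}\jb{\eta_t}^{-4}d\xi\lesssim\jb t^{-3}$, this has the required size.

By \eqref{S1}, for $r\le2\Lambda$,
\begin{equation}\label{gauss}
\big|(S(\tau)(v\cdot e))^\sharp\big|+\big|\nabla_\eta(S(\tau)(v\cdot e))^\sharp\big|\la|\hat e(\xi)|\,e^{-|\eta+a(\tau)\xi|^2/4}.
\end{equation}
Since $\jb\eta\lesssim\jb{\eta+a\xi}\jb{t\xi}$, the contribution of $u^r$ is
$$\la\jb\eta^{-2}\int_0^t\int_{r\le2\Lambda}\jb{t\xi}^2\jb{(t-\tau)\xi}^{-6}e^{-|\eta+a(\tau)\xi|^2/8}\,d\xi\,d\tau .$$
For $\tau\le t/2$ the inner integral is $\la\jb t^{-3}$. For $\tau\ge t/2$ we use $\jb{t\xi}\la\jb t\jb{t-\tau}^{-1}\jb{(t-\tau)\xi}$, and the inner integral is $\la\jb t^{-1}\jb{t-\tau}^{-2}$. Both bounds suffice.

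Consider $u_{T,T'}$. By Lemma \ref{kick}(1), up to a negligible term,
$$|u_{T,T'}^\sharp|+|\nabla_\eta u_{T,T'}^\sharp|\la T^{-1}1_{r\ge1/(8\Lambda)}\sum_\pm\int_{|v|\le\Lambda}\ell\jb{\ell p}^{-2}dv\la T^{-1}.$$
By \eqref{gauss}, the left-hand side is negligible unless $|\eta+a(\tau)\xi|\le\Lambda$ for some $\tau$ in a fixed interval of length $O(\ell)$ in $[T',4T']$. Since $r\le r_0$, this requires $|\eta|\lesssim T'$. It also confines $\xi$ to the $O(\Lambda/T')$-neighborhood of the segment traced by $-\eta/a(\tau)$, whose length is $O(\ell/T')$. This neighborhood has measure $\la\ell\,T'^{-3}$. The contribution of $u_{T,T'}$ is thus
$$\la\frac\ell{TT'^3}=\frac1{T'^2\max(T,T')}\lesssim\jb\eta^{-2}\jb t^{-1}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Part (1) is Lemma \ref{spec}, and part (2) is Proposition \ref{str}. When $\nu$ is bounded below, part (3) follows from Lemma \ref{hypo}, so let $\nu$ be small.

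The frequencies $r\le\nu^{1/2}$ contribute $O(\nu^{3/2}e^{-c\nu t})$ to both $E_\lin$ and $f_\lin$. For the other frequencies of $E_\lin$ we use Lemma \ref{dec}. The wave part is $O(\jb t^{-3/2}e^{-c\nu t})$ by Lemma \ref{osc} and \eqref{gam}. The remainder is $O(\jb\xi^{-6}\jb{t\xi}^{-6})$, and it is also $O(e^{-c\nu t})$ by Lemma \ref{hypo}. Interpolating these two bounds and integrating in $\xi$ gives \eqref{linE}.

The frequencies $r\ge\Lambda$ contribute to $f_\lin$ a negligible multiple of $e^{-c\nu t}$. So \eqref{linf} follows from \eqref{Linf}, with $\delta_1$ small.
\end{proof}

\section{The nonlinear system}\label{s4}

We begin with rough data.

\begin{proof}[Proof of Theorem \ref{thm3}]
Use the norm $\|u\|_*=\|u\|_{L^\infty_tX^k}+\|E[u]\|_{L^2_tY^k}$. Let $B(u,u')$ be the solution of the linear equation with source $\nabla^*\!\cdot(E[u]u')$ and zero data. By Proposition \ref{str} and \eqref{prod},
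$$\|U(t)u_0\|_*\lesssim\eps,\qquad\|B(u,u')\|_*\lesssim\nu^{-1/2}\|u\|_*\|u'\|_* .$$
The contraction principle gives a solution with $\|u\|_*\lesssim\eps$ and $\|u-U(t)u_0\|_*\lesssim\nu^{-1/2}\eps^2$. By Lemma \ref{hypo},
\begin{equation}\label{gron}
\frac d{dt}\cE_k+c\nu\cE_k\lesssim\nu^{-1}\|E\|_{Y^k}^2\cE_k ,
\end{equation}
and Gronwall's inequality gives the exponential decay. If $u,u'\in C([0,\infty);X^2)$ are two solutions with the same data, then
$$\|E[u]u-E[u']u'\|\lesssim(\|u\|_{X^2}+\|u'\|_{X^2})\|u-u'\|_{X^0}.$$
Uniqueness follows from Lemma \ref{hypo} with $k=0$.
\end{proof}

We return to the setting of Section \ref{s32}. Let $u_2$ be the quadratic correction,
$$\cT u_2-v\cdot E[u_2]=E_1\cdot\nabla^*u_1,\qquad u_2(0)=0 .$$
Its frequencies are at most $4\Lambda$. Put $\kappa(t)=(1+t)^{-1-\delta_1}$.

\begin{prop}\label{quad}
$\|u_2\|_{L^\infty_tX^k}+\|E[u_2]\|_{L^2_tY^k}\la1$, and $\|\nabla_v^lu_2(t)\|_{H^k_x\cH}\la\kappa^{-l}$ for $l\le k+1$.
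\end{prop}

\begin{proof}
For the first claim it is enough to bound the norms of Proposition \ref{str} with $k=0$. Let $t_1=\nu^{-1/2}$. By \eqref{fields}, $\nu^{-1/2}\|E_1u_1\|_{L^2(t_1,\infty;L^2_x\cH)}\la1$. So we need only consider $0\le t\le t_1$. There, by \eqref{fields}, \eqref{L2} and \eqref{S1},
\begin{equation}\label{easy}
\|E^r\cdot\nabla^*u_1\|\la\jb t^{-2},\qquad\|E^w\cdot\nabla^*u^{\rm near}\|\la\jb t^{-3/2}.
\end{equation}
These sources have zero density, so Proposition \ref{str} applies to them. For the remaining source, let
$$\cT h=E^w\cdot\nabla^*u^{\rm far},\qquad h(0)=0 .$$

\emph{Step 1: $\|h(t)\|\la1$.} By \eqref{easy} we may replace $u^{\rm far}$ by $u_1$. Put $W=\nabla^*u_1$. It suffices to bound, for each $T\le t_1$, the solution of $\cT h_T=E^w_T\cdot W$ with zero data. We may assume $t\le\min(4T,t_1)$, since the source vanishes for $t\ge4T$.

Let $A=\int_0^tS(\tau)E^w_T(t-\tau)\,d\tau$, so that $\cT A=E^w_T$. The part of $A$ cut off by $\chi(\tau/\Lambda^3)$ is $\la T^{-3/2}$, together with its $v$-gradient. The rest is a sum of terms $\cJ$, and $\nabla_v$ produces a factor $a(\tau)\xi$. By Lemma \ref{kick},
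\begin{equation}\label{A}
|A|\la T^{-1},\qquad|\nabla_vA|\la T^{-1}\min(T,T_\nu)\qquad\text{for }|v|\le\Lambda .
\end{equation}
Commutation gives $\cT W=\nabla^*(v\cdot E_1)+\nabla_xu_1+\nu W$. So \eqref{L2} yields
\begin{equation}\label{W}
\|W\|\la T,\qquad\|\cT W\|\la1,\qquad\|\nabla_vW\|\la\min(T,T_\nu)^2 .
\end{equation}
On $|v|\ge\Lambda$ we have $|A|+|\nabla_vA|\lesssim\nu^{-C}$, while the three norms in \eqref{W} are negligible. Indeed, by \eqref{S1} the Duhamel part of $u_1$ and its $v$-derivatives have $L^2_x$ norm at most $\nu^{-C}\jb v$. For $S(t)u_{1,0}$ we use \eqref{S2} and $\|\jb v^nS(t)g\|\lesssim\|\jb v^ng\|$, which follows from the moment bounds for the Ornstein-Uhlenbeck process.

The product rule $\cT(A\cdot W)=E^w_T\cdot W+A\cdot\cT W-2\nu\nabla_vA:\nabla_vW$ gives
$$h_T=A\cdot W-\int_0^tS(t-s)\big(A\cdot\cT W-2\nu\nabla_vA:\nabla_vW\big)(s)\,ds .$$
By \eqref{A} and \eqref{W}, $\|h_T\|\la1+\nu\min(T,T_\nu)^3\lesssim1$.

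\emph{Step 2: the density of $h$.} Let $\rho_h=\rho[h]$ and $g=E^wu^{\rm far}$. By \eqref{S3}, with $a$ and $\sigma$ evaluated at $t-s$,
$$\hat\rho_h(t,\xi)=-i\int_0^te^{-\sigma r^2}a\xi\cdot g^\sharp(s,\xi,a\xi)\,ds .$$
Since $|\hat E^w|\lesssim1$, Lemma \ref{tube} gives $(|g^\sharp|+|\nabla_\eta g^\sharp|)(s,\xi,\eta)\la\jb s^{-1}\jb\eta^{-2}$. We also have $a(0)=0$, $a\approx t-s$ and $a\sigma'r^2e^{-\sigma r^2}\lesssim1$. Therefore
$$|\hat\rho_h|+r^{-1}|\partial_t\hat\rho_h|\la\int_0^t\jb s^{-1}\jb{(t-s)\xi}^{-1}ds\la(1+r^{-1})\jb t^{-1}.$$
These functions are supported in $r\le4\Lambda$, where $r^{-1}$ is square integrable. Hence
\begin{equation}\label{rhoh}
\|(\partial_t+v\cdot\nabla_x)\rho_h\|_{X^0}\la\jb t^{-1}.
\end{equation}

\emph{Step 3: conclusion.} The function $h-\rho_h$ has no field, and $\|h-\rho_h\|_{X^0}\le\|h\|$. The part of $u_2$ generated by $E^w\cdot\nabla^*u^{\rm far}$ equals $h-\rho_h+h'$, where
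$$\cT h'-v\cdot E[h']=(\partial_t+v\cdot\nabla_x)\rho_h,\qquad h'(0)=0 .$$
Step 1, \eqref{rhoh} and Proposition \ref{str} now prove the first claim.

By \eqref{yn} and Proposition \ref{point}, $\|\nabla_v^nu_2\|\la(\Lambda\jb t)^{n+2}$ for each fixed $n$. Interpolating with $\|u_2\|\la1$ by \eqref{herm}, for some $n\ge k+2/\delta_1$, proves the second claim.
\end{proof}

For the remainder we use the norms
$$\tn g^2=\sum_{l=0}^k\kappa^{2l}\|\nabla_v^lg\|^2_{H^{k-l}_x\cH},\qquad
\|w\|_\cW=\sup_{t\ge0}\big(\tn w+\|E[w]\|_{L^2}\big)+\|E[w]\|_{L^2_tY^k}.$$

\begin{lem}\label{stab}
Let $E^\flat=\nabla\Phi^\flat$, where $|\Phi^\flat|\le1$ and
\begin{equation}\label{flat}
\int_0^\infty\big(\|\Phi^\flat\|_{L^\infty}+\|\partial_t\Phi^\flat\|_{L^\infty}+\kappa^{-1}\|E^\flat\|_{W^{k,\infty}}\big)dt\le1 .
\end{equation}
If $\cT w-v\cdot E[w]=E^\flat\cdot\nabla^*w+\nabla^*\!\cdot(g_1+g_2)$ and $w(0)=0$, then
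$$\|w\|_\cW\lesssim\int_0^\infty\tn{\nabla^*\!\cdot g_1}\,dt+\nu^{-1/2}\Big(\int_0^\infty\tn{g_2}^2dt\Big)^{1/2}.$$
\end{lem}

\begin{proof}
For $|\alpha|+|\beta|\le k$ put $\mathcal Z=\kappa^{|\beta|}\partial_x^\alpha\partial_v^\beta$. Then
$$\Big(\cT+|\beta|\Big(\nu-\frac{\kappa'}\kappa\Big)-E^\flat\cdot\nabla^*\Big)\mathcal Zw=\mathcal Z\big(v\cdot E[w]+\nabla^*\!\cdot g_1\big)+\nabla^*\!\cdot\mathcal Zg_2+\mathcal R,$$
where the commutators satisfy
$$\|\mathcal R\|\lesssim\big(\kappa+\kappa^{-1}\|E^\flat\|_{W^{k,\infty}}\big)\tn w+\kappa\tn{g_2}.$$
Multiply by $e^{-\Phi^\flat}M\mathcal Zw$ and integrate. The terms $v\cdot\nabla_x$ and $E^\flat\cdot\nabla^*$ each give $\frac12\iint v\cdot E^\flat|\mathcal Zw|^2e^{-\Phi^\flat}M$, and they cancel. Define
$$\cE=\sum_{\mathcal Z}\iint|\mathcal Zw|^2e^{-\Phi^\flat}M\,dxdv+\sum_{|\alpha|\le k}\|\partial^\alpha E[w]\|^2_{L^2}\approx\tn w^2+\|E[w]\|_{L^2}^2 .$$
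All the sources have zero density, so $\partial_t\hat E[w]=-\mathbb P\hat j[w]$. For $\beta=0$, the term $v\cdot E[w]$ therefore gives $-\frac12\frac d{dt}\|\partial^\alpha E[w]\|^2_{L^2}+O(\|\Phi^\flat\|_{L^\infty}\cE)$. For $|\beta|=1$ it gives $O(\kappa\cE)$, and for $|\beta|\ge2$ it vanishes. The term $\nabla^*\!\cdot\mathcal Zg_2$ is absorbed by the dissipation $\nu\|\nabla_v\mathcal Zw\|^2$, at the cost $C\nu^{-1}\tn{g_2}^2$. If $\iota(t)$ denotes the integrand in \eqref{flat}, we obtain
$$\frac{d\cE}{dt}\lesssim(\kappa+\iota)\cE+\tn{\nabla^*\!\cdot g_1}\,\cE^{1/2}+\nu^{-1}\tn{g_2}^2 .$$
Gronwall's inequality bounds $\sup_t\cE$. Finally, we apply Proposition \ref{str} with $k-1$ in place of $k$, noting that $\|E^\flat\cdot\nabla^*w\|_{X^{k-1}}\lesssim\iota\,\tn w$.
\end{proof}

For fixed $\nu$, the term $E^\flat\cdot\nabla^*w$ is of lower order relative to the diffusion. So this linear problem is solvable when $E^\flat$ is bounded with its $x$-derivatives, and the computation above is justified by the usual regularization.

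\begin{proof}[\textbf{Proof of Theorem \ref{thm2}}]
When $\nu$ is bounded below, the result follows from Theorem \ref{thm3} with $\eps_0$ small. So let $\nu$ be small and $\eps\le\nu^{1/4+\delta}$. Choose $\delta_1$ so small that every factor $\Lambda^{C_0}$ below is at most $\nu^{-\delta/2}$. Define $u_1$, $u_{\rm rest}$ and $u_2$ from the normalized datum $f_0/\eps$. We look for the solution in the form
$$u=\eps u_1+w,\qquad w=w_0+R,\qquad w_0=\eps u_{\rm rest}+\eps^2u_2,\qquad R(0)=0 .$$

The frequencies of $u_{\rm rest}$ lie in $\{r\le\nu^{1/2}\}\cup\{r\ge\Lambda\}$. The first set has measure $O(\nu^{3/2})$, and the second carries a negligible part of the data. By Proposition \ref{str} and \eqref{yn},
$$\|u_{\rm rest}\|_{L^\infty_tX^k}+\|E[u_{\rm rest}]\|_{L^2_tY^k}\lesssim\nu^{3/4},\qquad\|\nabla_v^lu_{\rm rest}\|_{H^k_x\cH}\lesssim\nu^{3/4}\jb t^l\quad(l\le k+1).$$
With Proposition \ref{quad}, this gives
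\begin{equation}\label{w0}
\|w_0\|_\cW+\sup_t\kappa\tn{\nabla^*w_0}\la\eps_1:=\eps^2+\eps\nu^{3/4}.
\end{equation}

Write $E_1=\nabla\Phi_1$ and $\chi_\nu=\chi(t/T_\nu)$, and put $\Phi^\flat=\eps\chi_\nu\Phi_1$. We have $\Phi_1=\Delta^{-1}\dv E_1$ and $\partial_t\Phi_1=-\Delta^{-1}\dv j[u_1]$. The inequality $\|\Delta^{-1}\dv e\|_{L^\infty}\lesssim\|e\|_{L^2}^{2/3}\|e\|_{L^\infty}^{1/3}$, together with \eqref{fields} and \eqref{Linf}, gives
$$|\Phi_1|+|\partial_t\Phi_1|\la\jb t^{-1/2}.$$
Also $\kappa^{-1}\la\jb t$ on the support of $\chi_\nu$. So the left-hand side of \eqref{flat} is $\la\eps T_\nu^{1/2}=\eps\nu^{-1/6}$, and Lemma \ref{stab} applies.

Equation \eqref{equ} is equivalent to $\cT R-v\cdot E[R]=E^\flat\cdot\nabla^*R+\nabla^*\!\cdot(g_1+g_2)$, where
$$g_1=\eps\chi_\nu\big(E_1w_0+E[w]u_1\big),\qquad g_2=\eps(1-\chi_\nu)\big(E_1w+E[w]u_1\big)+E[w]w .$$
We estimate $E_1$ in $W^{k,\infty}$ by \eqref{fields}. In the product $E[w]u_1$ we put $E[w]$ in $H^k$ and use \eqref{Linf} for $u_1$. With \eqref{prod} and \eqref{w0}, we obtain
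\begin{align*}
\tn{\nabla^*\!\cdot g_1}&\la\eps\chi_\nu\jb t^{-1/2}(\eps_1+\|w\|_\cW),\\
\tn{g_2}&\la\big(\eps1_{t\ge T_\nu}\jb t^{-3/2}+\|E[w]\|_{Y^k}\big)\|w\|_\cW .
\end{align*}
Given $R$, let $\Psi(R)$ be the solution of the linear problem of Lemma \ref{stab} with these sources. Since $T_\nu^{1/2}=\nu^{-1/2}T_\nu^{-1}=\nu^{-1/6}$,
$$\|\Psi(R)\|_\cW\la\big(\eps\nu^{-1/6}+\nu^{-1/2}(\eps_1+\|R\|_\cW)\big)(\eps_1+\|R\|_\cW).$$
On the ball $\|R\|_\cW\le\eps^2$ the first factor is $O(\eps\nu^{-1/4})$, and $\eps\nu^{-1/4}\le\nu^\delta$. Hence
$$\|\Psi(R)\|_\cW\la(\nu^\delta+\nu^{1/2})\eps^2,\qquad\|\Psi(R)-\Psi(R')\|_\cW\la\nu^\delta\|R-R'\|_\cW,$$
where the second bound follows from the same bilinear estimates. For small $\nu$, the map $\Psi$ is thus a contraction of this ball. Its fixed point gives a global solution $u$, which is unique by the argument in the proof of Theorem \ref{thm3}.

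Since $u-\eps(u_1+u_{\rm rest})=\eps^2u_2+R$, Proposition \ref{quad} gives \eqref{m2}. With Proposition \ref{str}, it follows that $\|u\|_{L^\infty_tX^k}+\|E\|_{L^2_tL^\infty_x}\lesssim\eps$. By \eqref{fields}, $\|E_1\|_{Y^k}\la\jb t^{-3/2}$, and therefore
$$\nu^{-1}\int_{\nu^{-1/2}}^\infty\|E\|_{Y^k}^2dt\la\eps^2+\nu^{-1}\eps_1^2\lesssim\nu^{1/2}+\nu^{4\delta}.$$
So \eqref{gron}, applied from the time $\nu^{-1/2}$, gives the exponential decay in \eqref{m1}. Finally, \eqref{m3} follows from \eqref{m2}, Theorem \ref{thm1} and the embedding $H^2\subset L^\infty$.
\end{proof}

\begin{thebibliography}{99}
\small
\setlength{\itemsep}{0pt}

\bibitem{Bed} J. Bedrossian, Suppression of plasma echoes and Landau damping in Sobolev spaces by weak collisions in a Vlasov-Fokker-Planck equation. Ann. PDE, 3 (2017), Paper No. 19.

\bibitem{BMM1} J. Bedrossian, N. Masmoudi and C. Mouhot, Landau damping in finite regularity for unconfined systems with screened interactions. Comm. Pure Appl. Math., 71 (2018), 537--576.

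\bibitem{BMM2} J. Bedrossian, N. Masmoudi and C. Mouhot, Linearized wave-damping structure of Vlasov-Poisson in $\R^3$. SIAM J. Math. Anal., 54 (2022), 4379--4406.

\bibitem{BZZ} J. Bedrossian, W. Zhao and R. Zi, Landau damping, collisionless limit, and stability threshold for the Vlasov-Poisson equation with nonlinear Fokker-Planck collisions. arXiv:2402.14082.

\bibitem{CLN} S. Chaturvedi, J. Luk and T. T. Nguyen, The Vlasov-Poisson-Landau system in the weakly collisional regime. J. Amer. Math. Soc., 36 (2023), 1103--1189.

\bibitem{DMS} J. Dolbeault, C. Mouhot and C. Schmeiser, Hypocoercivity for linear kinetic equations conserving mass. Trans. Amer. Math. Soc., 367 (2015), 3807--3828.

\bibitem{Guo1} Y. Guo, Smooth irrotational flows in the large to the Euler-Poisson system in $\R^{3+1}$. Comm. Math. Phys., 195 (1998), 249--265.

\bibitem{Guo2} Y. Guo, The Vlasov-Poisson-Landau system in a periodic box. J. Amer. Math. Soc., 25 (2012), 759--812.

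\bibitem{HNR} D. Han-Kwan, T. T. Nguyen and F. Rousset, On the linearized Vlasov-Poisson system on the whole space around stable homogeneous equilibria. Comm. Math. Phys., 387 (2021), 1405--1440.

\bibitem{HJ} H. J. Hwang and J. Jang, On the Vlasov-Poisson-Fokker-Planck equation near Maxwellian. Discrete Contin. Dyn. Syst. Ser. B, 18 (2013), 681--691.

\bibitem{IPWW} A. D. Ionescu, B. Pausader, X. Wang and K. Widmayer, Nonlinear Landau damping for the Vlasov-Poisson system in $\R^3$: the Poisson equilibrium. Ann. PDE, 10 (2024), Paper No. 2.

\bibitem{KT} M. Keel and T. Tao, Endpoint Strichartz estimates. Amer. J. Math., 120 (1998), 955--980.

\bibitem{LB} A. Lenard and I. B. Bernstein, Plasma oscillations with diffusion in velocity space. Phys. Rev., 112 (1958), 1456--1459.

\bibitem{LYSZ} H.-L. Li, T. Yang, J.-W. Sun and M.-Y. Zhong, Large time behavior of solutions to Vlasov-Poisson-Landau (Fokker-Planck) equations (in Chinese). Sci. Sin. Math., 46 (2016), 981--1004.

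\bibitem{Luo1} Y. Luo, Weak collision effect on nonlinear Landau damping for the Vlasov-Poisson-Fokker-Planck system. arXiv:2401.05601.

\bibitem{Luo2} Y. Luo, Eventual collisional relaxation after large echo-driven amplification in a weakly collisional Vlasov-Poisson-Fokker-Planck system. arXiv:2611.16761.

\bibitem{MV} C. Mouhot and C. Villani, On Landau damping. Acta Math., 207 (2011), 29--201.

\bibitem{NWZ} Q.-H. Nguyen, D. Wei and Z. Zhang, A new proof of nonlinear Landau damping for the 3D Vlasov-Poisson system near Poisson equilibrium. arXiv:2411.18408.

\bibitem{Ng} T. T. Nguyen, Landau damping below survival threshold. arXiv:2412.18620.

\bibitem{Sh} J. Shatah, Normal forms and quadratic nonlinear Klein-Gordon equations. Comm. Pure Appl. Math., 38 (1985), 685--696.

\bibitem{Tr} I. Tristani, Landau damping for the linearized Vlasov Poisson equation in a weakly collisional regime. arXiv:1603.07219.

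\bibitem{ZZ1} W. Zhao and R. Zi, Optimal stability threshold in lower regularity spaces for the Vlasov-Poisson-Fokker-Planck equations. arXiv:2603.29204.

\bibitem{ZZ2} W. Zhao and R. Zi, Stability of plasma echo growth and the sharp Sobolev stability threshold for the Vlasov-Poisson-Landau equation. arXiv:2611.20080.

\bibitem{Zhong} M. Zhong, Green's function and pointwise behaviors of the Vlasov-Poisson-Fokker-Planck system. arXiv:2208.03627.

\end{thebibliography}
\end{document}
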